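\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ASL}{\operatorname{ASL}}
\newcommand{\Gap}{\operatorname{Gap}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mthm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Gaps and arithmetic random sets]{A positive gap characterizes arithmetic $\SL(d,\R)$-invariant random sets in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

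\begin{document}

\begin{abstract}
Let $d\ge3$. We prove that an ergodic $\SL(d,\R)$-invariant random closed subset of $\R^d$ either has a dense difference set or is contained in a homogeneous cut-and-project set. Up to passing to subsets, this settles the uniformly discrete case of a problem of Marklof in these dimensions. In the plane, such a containment exists exactly when the gap is less than $\varepsilon$ with probability $O(\varepsilon^2)$.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

For $d\ge2$, let $G=\SL(d,\R)$, and let $\Cl(\R^d)$ be the space of closed subsets of $\R^d$ with the Chabauty--Fell topology. An \emph{invariant random set} is a random element $P$ of $\Cl(\R^d)$ whose law is $G$-invariant. It is \emph{ergodic} if its law is. Put
$$\Gap(P)=\inf\{|x-y|: x,y\in P,\ x\ne y\}.$$
A set with positive gap is called \emph{uniformly discrete}.

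A lattice $\cL\subset\R^d\times\R^m$, $m\geq 0$, defines the \emph{cut-and-project set}
$$\Lambda(\cL)=\{x\in\R^d: (x,x^*)\in\cL\text{ for some }x^*\text{ with }|x^*|\le1\}.$$
Let $G$ act on the factor $\R^d$. A random lattice is \emph{homogeneous} if its law is the $H$-invariant probability measure on a closed orbit of a closed connected group $H$, with $G\subset H\subset\SL(d+m,\R)$. Such an $H$ is conjugate to the identity component of the real points of a $\mathbb Q$-group; see \cite[\S2]{RSW}. We call $P$ \emph{arithmetic} if it has a $G$-invariant coupling with a homogeneous random lattice $\cL$ such that $P\subset\Lambda(\cL)$ almost surely.

Marklof and Str\"ombergsson \cite{MS} showed that random cut-and-project sets govern the free path lengths in a quasicrystal. The following problem was recorded by Weiss.

\begin{problem}[Marklof, {\cite[Problem 2.8.1]{Open}}]\label{Marklof}
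Classify the probability measures on $\Cl(\R^d)$ which are invariant under $\SL(d,\R)$, and those which are invariant under $\ASL(d,\R)=\SL(d,\R)\ltimes\R^d$.
\end{problem}

In \cite{Veech}, Veech proved a Siegel formula for invariant random measures, assuming a growth bound. Solan, Solomon and Weiss \cite{SSW} solved a topological analogue of Problem~\ref{Marklof}. R\"uhr, Smilansky and Weiss \cite{RSW} classified the ergodic measures which are assumed to be carried by irreducible cut-and-project sets. Recently, Fr\k{a}czyk and Machado \cite{FM} studied $\ASL(d,\Z)$-invariant random subsets of $\Z^d$, and proposed to describe the affine case in $\R^d$ by invariant couplings with cut-and-project sets. In the plane, Wu \cite{Wu} showed that the holonomy vectors of a non-arithmetic lattice surface have gap zero.

Here we derive the cut-and-project structure from the gap alone. We assume neither translation invariance nor any moment condition.

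\begin{mthm}\label{main}
Let $d\geq2$ and let $P\subset\R^d$ be an ergodic invariant random set. The following are equivalent:
\begin{enumerate}
\item $P$ is arithmetic.
\item $\Prob(\Gap(P)<\varepsilon)=O(\varepsilon^d)$ as $\varepsilon\to0$.
\end{enumerate}
If $d\ge3$, they are also equivalent to each of the following:
\begin{enumerate}\setcounter{enumi}{2}
\item $\Gap(P)>0$ almost surely.
\item With positive probability, $P-P$ is not dense in $\R^d$.
\end{enumerate}
\end{mthm}

The passage from (4) to (2) comes from a result on arbitrary closed sets. Let $B_T$ be the closed ball of radius $T$ about $0$. For $D\subset\R^d$, let $r(D)$ be the distance from $0$ to $D\setminus\{0\}$, and let $\ell_T(D)$ be the number of lines through $0$ which meet $(D\setminus\{0\})\cap B_T$.

\begin{mthm}\label{closed}
Let $d\ge3$ and let $D\subset\R^d$ be an ergodic invariant random set. Then either $D=\R^d$ almost surely, or there is a constant $C$ such that
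$$\Prob(r(D)<T)\le CT^d\quad\text{and}\quad \E\,\ell_T(D)\le CT^d\qquad\text{for all }T>0.$$
\end{mthm}

These theorems do not solve Problem~\ref{Marklof} in full, since they do not classify the point processes with dense difference set. For $d=2$ we do not know whether (3) implies (2).

Theorem~\ref{closed} follows from Oh's sharp form of property (T) \cite{Oh}. It shows that the short differences of $P$ have finitely many directions, so that $P$ has finitely many local patterns up to homothety. To control the scale factors we use the shears which fix these directions. Each unipotent group supplies about $\rho$ relative positions which occur frequently in $P\cap B_\rho$. Composing $d$ such families gives a set of large energy in the affine group. By an Elekes-type theorem \cite{Elekes,PRRW}, a positive proportion of $P\cap B_\rho$ then has small doubling, and an average over rotations extends this to all of $P\cap B_\rho$. Composing families from different unipotent subgroups and counting coincidences is also the method of Hao \cite{Hao} for trace sets of nonuniform lattices. The link between small doubling and Meyer sets appears in work of Konieczny \cite{Kon}.

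Section 2 collects the tools. Theorem~\ref{closed} is proved in Section 3 and Theorem~\ref{main} in Section 4. Section 5 contains a corollary on sumsets.

\section{Definitions, notations, and some preliminaries}

\subsection{Invariant random sets}
We write $K=\operatorname{SO}(d)$, with Haar probability measure $dk$, and $x=(x_1,x')\in\R\times\R^{d-1}$. For $R\ge1$ and $s\in\R$, put
$$a_R=\diag\big(R^{-1},R^{\frac1{d-1}},\dots,R^{\frac1{d-1}}\big),\qquad n_sx=x+sx_2e_1.$$
Let $\cC=\{x:0<x_1\le1,\ |x'|\le x_1\}$. Then $a_R^{-1}(T\cC)$ is the part $0<x_1\le TR$ of the cone $|x'|\le R^{-d/(d-1)}x_1$. Let $p_R\asymp R^{-d}$ be the normalized solid angle of this cone. For $u\ne0$,
\begin{equation}\label{cone}
p_R\,\mathbf 1_{B_{TR}}(u)\le\int_K\mathbf 1_{T\cC}(a_Rku)\,dk\le p_R\,\mathbf 1_{B_{2TR}}(u).
\end{equation}

Let $Z(P)\subset\R^d\setminus\{0\}$ be a locally finite set which depends measurably and equivariantly on an invariant random set $P$. The measure $\E\,|Z(P)\cap\cdot\,|$ is $G$-invariant. If it is finite on some nonempty open set, it is therefore a finite multiple of Lebesgue measure. We then say that $Z$ has \emph{finite intensity}.

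The next lemma goes back to Veech \cite{Veech}.

\begin{lemma}\label{mean}
If $P$ is ergodic and $f(P)$ is integrable, then $\int_Kf(a_RkP)\,dk\to\E f(P)$ in $L^1$ as $R\to\infty$.
\end{lemma}
\begin{proof}
By approximation, assume that $f$ is real, bounded and of mean zero. The squared $L^2$ norm of the average is $\int_K\E[f(a_Rka_R^{-1}P)f(P)]\,dk$. If $ke_1\ne\pm e_1$, then $a_Rka_R^{-1}\to\infty$. So the integrand tends to $0$ for almost every $k$ by the Howe--Moore theorem \cite[Theorem 2.2.20]{Zim}.
\end{proof}

A sequence $(f_s)_{s\in\N}$ in $[0,\infty]$ is \emph{tight} if the upper density of $\{s:f_s>\lambda\}$ tends to $0$ as $\lambda\to\infty$. Fix a Borel map $\sigma:\R^d\setminus\{0\}\to G$ with $\sigma(v)e_1=v$.

\begin{lemma}\label{recurrence}
Let $Z$ have finite intensity, and let $f:\Cl(\R^d)\to[0,\infty]$ be a Borel function which is finite on a $G$-invariant set of full measure. Then almost surely, for every $v\in Z(P)$, the sequence $f(n_s\sigma(v)^{-1}P)$ is tight.
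\end{lemma}
\begin{proof}
The measure $\E\sum_{v\in Z(P)}\delta_{(P,v)}$ is $G$-invariant, and its second marginal is a multiple of Lebesgue measure. Disintegrate it as $\int\nu_v\otimes\delta_v\,dv$, with finite measures $\nu_v$. As $G$ is transitive on $\R^d\setminus\{0\}$, we can arrange that $g_*\nu_v=\nu_{gv}$ for all $g$ and $v$ \cite[Proposition B.5]{Zim}. Then $\nu=\nu_{e_1}$ is $n_1$-invariant, $\nu_v=\sigma(v)_*\nu$, and $f$ is finite $\nu$-almost everywhere. By Birkhoff's theorem, for $\nu$-almost every $Q$ the density of $\{s:f(n_sQ)>\lambda\}$ is a conditional expectation of $\mathbf 1_{f>\lambda}$. This decreases to $0$ almost everywhere as $\lambda\to\infty$.
\end{proof}

\subsection{Matrix coefficients}
For $g\in G$ with singular values $\lambda_1\ge\dots\ge\lambda_d$, set
$$\xi(g)=\prod_{i\le d/2}\Big(\frac{\lambda_i}{\lambda_{d+1-i}}\Big)^{-1/2}\Big(1+\log\frac{\lambda_i}{\lambda_{d+1-i}}\Big).$$

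\begin{theorem}[{\cite[Theorem 1.1]{Oh}}]\label{Oh}
Let $d\ge3$, and let $\pi$ be a unitary representation of $G$ without nonzero invariant vectors. For all $K$-finite vectors $f,h$,
$$|\langle\pi(g)f,h\rangle|\le C_d\big(\dim\langle Kf\rangle\dim\langle Kh\rangle\big)^{1/2}\,\xi(g)\,\|f\|\,\|h\|.$$
\end{theorem}

\subsection{Combinatorics and Meyer sets}
For a finite subset $X$ of a group, the \emph{energy} $\mathcal E(X)$ is the number of solutions of $\gamma_1^{-1}\gamma_2=\gamma_3^{-1}\gamma_4$ with all $\gamma_i\in X$.

\begin{theorem}[{\cite[Theorem 2.1]{PRRW}}]\label{affine}
Let $\mathbb F$ be a field of characteristic zero. Let $X$ be a finite set of maps $z\mapsto x+tz$, $t\neq0$, viewed as points $(x,t)\in\mathbb F^2$. Suppose that each line contains at most $m_1$ points of $X$, and each line $t=\mathrm{const}$ at most $m_0$. Then, for an absolute constant $C$,
$$\mathcal E(X)\le C\big(m_0^{1/2}|X|^{5/2}+m_1|X|^2\big).$$
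\end{theorem}

\begin{theorem}[see \cite{TV}]\label{additive}
Let $A$ be a finite nonempty subset of an abelian group.
\begin{enumerate}
\item \emph{(Balog--Szemer\'edi--Gowers)} If $\mathcal E(A)\ge\delta|A|^3$, then there is $Y\subset A$ with $|Y|\ge c|A|$ and $|Y-Y|\le|Y|/c$, where $c=c(\delta)>0$.
\item \emph{(Pl\"unnecke--Ruzsa)} If $|A-A|\le C|A|$, then the iterated sumsets satisfy $|iA-jA|\le C^{i+j}|A|$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{Ungar}]\label{Ungar}
A non-collinear set of $n$ points in the plane determines at least $n-1$ directions.
\end{theorem}

A set $X\subset\R^d$ is \emph{relatively dense} if $X+B_T=\R^d$ for some $T$. It is a \emph{Meyer set} if, in addition, $X-X$ is uniformly discrete.

\begin{theorem}[\cite{Meyer}, {\cite[Theorem 3.1]{Lag}}]\label{Meyer}
The group $\Gamma$ generated by a Meyer set $X$ is finitely generated. Every homomorphism $\Gamma\to\R^n$ is, on $X$, at bounded distance from a linear map $\R^d\to\R^n$.
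\end{theorem}

\section{Closed sets}
In this section $d\ge3$, and $D$ is an ergodic invariant random set which is not almost surely $\R^d$. Let $\mu$ be its law, and let $\pi$ be the representation of $G$ on the functions of mean zero in $L^2(\mu)$. For $R\ge1$ put
$$b_R=\diag(R,\dots,R,R^{1-d}),\qquad\text{so that}\qquad\xi(b_R)=R^{-d/2}(1+d\log R).$$

\subsection{Step one: $D$ does not accumulate at $0$.}

\begin{lemma}\label{isolated}
Almost surely $r(D)>0$.
\end{lemma}
\begin{proof}
Some fixed ball is missed by $D$ with positive probability. By transitivity, there is $\delta\in(0,1/8)$ such that the event $\mathcal A=\{D\cap(e_1+B_{4\delta})=\emptyset\}$ has positive measure. Let $\mathcal B_R$ be the event that $D$ meets $R^{-1}(e_1+B_\delta)$. Let $\psi$ be a smooth probability density on $K$ supported in $\{\|k-I\|<\delta/2\}$.

The matrix $R^{-1}b_R$ fixes $e_1$ and has norm $1$. So for $k,k'$ in the support of $\psi$, the element $k'b_Rk$ maps $R^{-1}(e_1+B_\delta)$ into $e_1+B_{4\delta}$. Thus $k'b_Rk\mathcal B_R\cap\mathcal A=\emptyset$. With $f=\mathbf 1_{\mathcal B_R}-\mu(\mathcal B_R)$ and $h=\mathbf 1_{\mathcal A}-\mu(\mathcal A)$, this gives
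$$\mu(\mathcal B_R)\mu(\mathcal A)=|\langle\pi(b_R)\pi(\psi)f,\pi(\psi)^*h\rangle|.$$
Let $\psi=\sum_\tau\psi_\tau$ be the Peter--Weyl expansion. The $K$-orbits of $\pi(\psi_\tau)f$ and $\pi(\psi_\tau)^*h$ span spaces of dimension at most $(\dim\tau)^2$, and $\sum_\tau\dim\tau\,\|\psi_\tau\|_1<\infty$ because $\psi$ is smooth. By Theorem~\ref{Oh}, the right side is at most $C\xi(b_R)\mu(\mathcal B_R)^{1/2}$. Hence $\mu(\mathcal B_R)=O(\xi(b_R)^2)$.

The shell $\frac12\le|u|\le1$ is covered by finitely many sets $tk(e_1+B_\delta)$, with $k\in K$ and $\frac12\le t\le1$. So $D$ meets the shell $2^{-j-1}\le|u|\le2^{-j}$ with probability $O(j^22^{-jd})$. The Borel--Cantelli lemma finishes the proof.
\end{proof}

\subsection{Step two: the sharp tail.}
We remove the logarithm by passing to convolution powers, as in \cite{CHH}.

\begin{lemma}\label{tail}
$\Prob(r(D)<\varepsilon)=O(\varepsilon^d)$.
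\end{lemma}
\begin{proof}
Let $\Phi(g)=\int_{S^{d-1}}|g\theta|^{-d/2}\,d\theta$, where $d\theta$ is the uniform probability measure. Then $\Phi$ is bi-$K$-invariant and $\int_K\Phi(gkg')\,dk=\Phi(g)\Phi(g')$. The substitution $\theta\mapsto g\theta/|g\theta|$ has Jacobian $|g\theta|^{-d}$, which gives $\Phi(g^{-1})=\Phi(g)$.

Let $g=\diag(\lambda_1,\dots,\lambda_d)$ with $\lambda_1\geq\dots\geq\lambda_d>0$, and let $j=\lfloor d/2\rfloor$. On the set where $|\theta_i|\le\lambda_{j+1}/\lambda_i$ for all $i\le j$, we have $|g\theta|\le\sqrt d\,\lambda_{j+1}$. Using $\det g=1$, we obtain
$$\Phi(g)\ge c\,\lambda_{j+1}^{\,j-d/2}\prod_{i\le j}\lambda_i^{-1}=c\prod_{i\le j}\Big(\frac{\lambda_i}{\lambda_{d+1-i}}\Big)^{-1/2}.$$
Therefore $\xi(g)\le C(1+\log\|g\|)^d\,\Phi(g)$ on $G$.

Let $\beta$ be the bi-$K$-invariant probability measure on $Kb_RK$, let $\check\beta$ be its image under inversion, and put $\beta_n=(\check\beta*\beta)^{*n}$. The measure $\beta_n$ is supported in $\{\|g\|\le R^{dn}\}$, and $\|\pi(\beta_n)\|$ can be computed on $K$-fixed vectors. By Theorem~\ref{Oh},
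$$\|\pi(\beta)\|^{2n}=\|\pi(\beta_n)\|\le C\int\xi\,d\beta_n\le C'(1+dn\log R)^d\,\Phi(b_R)^{2n}.$$
Letting $n\to\infty$, we get
$$\|\pi(\beta)\|\le\Phi(b_R)\le R^{-d/2}\int_{S^{d-1}}|(\theta_1,\dots,\theta_{d-1})|^{-d/2}\,d\theta=CR^{-d/2}.$$
The integral converges because $d/2<d-1$.

By Lemma~\ref{isolated}, the event $\mathcal A=\{r(D)\ge r_0\}$ has positive measure for some $r_0>0$. Let $\mathcal B=\{r(D)<r_0/R\}$. Every $g\in Kb_RK$ has norm $R$, so $g\mathcal B\cap\mathcal A=\emptyset$. As before, $\mu(\mathcal B)\mu(\mathcal A)\le\|\pi(\beta)\|\,\mu(\mathcal B)^{1/2}$. Hence $\mu(\mathcal B)=O(R^{-d})$.
\end{proof}

\subsection{Proof of Theorem~\ref{closed}}
Let $V(D)$ be the set of $u\in D\setminus\{0\}$ such that $tu\notin D$ for $0<t<1$. The theorem follows from Lemma~\ref{tail} and the next lemma, which also holds in the plane.

\begin{lemma}\label{lines}
Let $d\ge2$, and let $D$ be an invariant random set with $\Prob(r(D)<\varepsilon)=O(\varepsilon^d)$. Then $V(D)$ is locally finite and has finite intensity, and $\E\,\ell_T(D)\le CT^d$ for all $T>0$.
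\end{lemma}
\begin{proof}
Suppose that $u_1,\dots,u_n\in D\cap B_1$ span distinct lines. By \eqref{cone}, each set $\{k:a_Rku_i\in R^{-1}\cC\}$ has measure $p_R$, and these sets are disjoint for large $R$. Hence
$$\ell_1(D)\le\liminf_{R\to\infty}\ p_R^{-1}\int_K\mathbf 1\{r(a_RkD)<2/R\}\,dk.$$
By Fatou's lemma and invariance, $\E\,\ell_1(D)<\infty$. Since $D$ is closed and $r(D)>0$, each ray from $0$ which meets $D\setminus\{0\}$ contains exactly one point of $V(D)$. Thus
$$\ell_T(D)\le|V(D)\cap B_T|\le2\ell_T(D).$$
The invariant measure $\E\,|V(D)\cap\cdot\,|$ is then finite on $B_1$, so it is a multiple of Lebesgue measure.
\end{proof}

\section{Sets with a gap}
In \S\S4.1--4.4 we prove that (2) implies (1) in Theorem~\ref{main}. So $d\ge2$, and $P$ is ergodic and satisfies (2). A subset of $\{0\}$ lies in every lattice, so we assume that $P\not\subset\{0\}$ almost surely.

\subsection{Prestep: local counts are integrable.}
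Put
$$L_T(P)=\ell_T(P-P),\qquad M(P)=\sup_{x\in\R^d}|P\cap(x+B_1)|.$$
Lemma~\ref{lines} applies to $D=\overline{P-P}$, because $r(D)=\Gap(P)$. In particular $\E L_T<\infty$.

\begin{lemma}\label{M}
$\E M<\infty$.
\end{lemma}
\begin{proof}
Let $S=P\cap(x+B_1)$. If $S$ is collinear, then $|S|\le1+2/\Gap(P)$. Otherwise, project $S$ linearly and injectively onto a non-collinear planar set. This does not increase the number of directions, so $|S|\le1+L_2(P)$ by Theorem~\ref{Ungar}. Finally, $1/\Gap(P)$ is integrable by (2), as $d\ge2$.
\end{proof}

It follows that $P\setminus\{0\}$ has finite positive intensity. Choose $R_j\to\infty$ along which the convergence in Lemma~\ref{mean} holds almost surely for the countably many functions
\begin{equation}\label{family}
M,\qquad M\mathbf 1_{M>\lambda},\qquad L_T,\qquad |P\cap T\cC|\qquad(\lambda,T\in\N).
\end{equation}
By \eqref{cone} and the last of these, there is $\delta_0>0$ such that almost surely, for every $T\in\N$,
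\begin{equation}\label{density}
|P\cap B_{2TR_j}|\ge\delta_0(2TR_j)^d\quad\text{for all large }j.
\end{equation}
Next apply Lemma~\ref{recurrence} to $Z(P)=V(\overline{P-P})$. Almost surely, for every nonzero $w\in P-P$ there is $q\in G$ such that
\begin{equation}\label{tight}
qw\in\R_{>0}e_1,\quad\text{and}\quad\frac1{\Gap(n_sqP)}\ \text{ and }\ L_T(n_sqP)\ \ (T\in\N)\ \text{ are tight in }s.
\end{equation}

Until the end of \S4.3 we fix a realization $P$ with all these properties, with $\Gap(P)>0$ and with every $L_T(P)$ finite. Constants may depend on $P$.

\subsection{Step one: a dense subset has small doubling.}
The goal of this subsection is the following lemma.

\begin{lemma}\label{piece}
There is $c_0>0$ such that, for all large $\rho$ with $|P\cap B_\rho|\ge\delta_0\rho^d$, there is $Y\subset P\cap B_\rho$ with $|Y|\ge c_0\rho^d$ and $|Y-Y|\le|Y|/c_0$.
\end{lemma}

Let $\mathcal H$ be the group of homotheties $z\mapsto x+tz$ of $\R^d$ with $t>0$. We write its elements as $(x,t)$ and call $x$ the \emph{base point}. Note that
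$$(x,t)^{-1}(y,t')=\Big(\frac{y-x}t,\frac{t'}t\Big).$$
Fix $\tau\ge1$ and a basis $w_1,\dots,w_d$ of $\R^d$ contained in $P-P$. Call $X\subset\mathcal H$ \emph{$\rho$-admissible} if its elements have distinct base points, and every $(x,t)\in X$ satisfies
$$x\in P\cap B_\rho,\qquad \tau^{-1}\le t\le\tau,\qquad x+tw_i\in P\quad(1\le i\le d).$$
Such a set has $O(\rho^d)$ elements. In the next two lemmas the constants may depend on $\tau$ and the basis, but not on $\rho$ or $X$.

\begin{lemma}\label{shear}
For every $\delta>0$ there is $c>0$ with the following property. Let $\rho$ be large, let $X$ be $\rho$-admissible with $|X|\ge\delta\rho^d$, and let $1\le i\le d$. Then there is $W\subset\mathcal H$ with $c\rho\le|W|\le\rho$ such that every $h=(a,\kappa)\in W$ satisfies
$$\operatorname{dist}(a,\R w_i)\le1/c,\qquad|\{\gamma\in X:\gamma h\in X\}|\ge c\rho^d.$$
\end{lemma}
\begin{proof}
Take $q$ as in \eqref{tight} for $w_i$, and put $g_s=n_sq$. Then $g_sw_i=\alpha e_1$, with $\alpha>0$ independent of $s$. Choose $\eta>0$ so that $\{s:\Gap(g_sP)<\eta\}$ has upper density less than $1/4$.

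Tile $\R^d$ by cubes of side $T$ parallel to the axes, and let $1\le s\le\rho/T$. Since $\|n_{-s}\|\le2s$, the cubes which meet $g_sB_\rho$ lie in
$$g_sB_\rho+B_{T\sqrt d}\subset n_sB_{(\|q\|+2\sqrt d)\rho}.$$
So there are at most $C_0(\rho/T)^d$ of them, where $C_0$ depends only on $q$ and $d$. Call a cube \emph{full} if it contains $g_sx$ for at least $\delta T^d/(2C_0)$ base points $x$ of $X$. Then $g_s$ maps at least $\delta\rho^d/2$ base points into full cubes.

An $\eta$-separated set has $O_\eta(T^{d-1})$ points in the part of a cube where the second coordinate is within $1$ of a given number. Fix $T\geq1$ so large that this is less than $\delta T^d/(2C_0)$. Fix an integer $T'\ge T\sqrt d+\tau\alpha$, and then $\lambda$ so that $\{s:L_{T'}(g_sP)>\lambda\}$ has upper density less than $1/4$. For large $\rho$, at least $\rho/(3T)$ integers $s\in[1,\rho/T]$ satisfy
$$\Gap(g_sP)\ge\eta\quad\text{and}\quad L_{T'}(g_sP)\le\lambda.$$

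Fix such an $s$. For each $(x,t)\in X$ with $g_sx$ in a full cube, there is $(y,t')\in X$ such that $g_sy$ is in the same cube and $|(g_s(y-x))_2|\ge1$. Write $(a,\kappa)=(x,t)^{-1}(y,t')$ and $b=g_sa$. Then $|b|\le\tau T\sqrt d$ and $|b_2|\ge1/\tau$. The three vectors
\begin{align*}
tb&=g_s(y-x),\\
t(b-\alpha e_1)&=g_s(y-x-tw_i),\\
t(b+\kappa\alpha e_1)&=g_s(y+t'w_i-x)
\end{align*}
belong to $g_s(P-P)\cap B_{T'}$. Since $b\notin\R e_1$, the lines spanned by the first two determine $b$, and the line spanned by the third then determines $\kappa$. So $(a,\kappa)$ takes at most $\lambda^3$ values. One of them, say $h_s$, occurs for at least $\delta\rho^d/(2\lambda^3)$ elements $(x,t)$.

For $h_s=(a,\kappa)$ we have $qa=b-sb_2e_1$. Hence $a$ is at bounded distance from $\R w_i$, and $(qa)_1/(qa)_2=-s+O(1)$. The second relation shows that the fibers of $s\mapsto h_s$ have bounded size. Let $W$ be the set of all $h_s$.
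\end{proof}

\begin{lemma}\label{energy}
For every $\delta>0$ there is $c>0$ such that, for large $\rho$, every $\rho$-admissible $X$ with $|X|\ge\delta\rho^d$ has $\mathcal E(X)\ge c\rho^{3d}$.
\end{lemma}
\begin{proof}
We construct sets $X=X_0\supset X_1\supset\dots\supset X_d$, each of size $\gg\rho^d$. Given $X_{i-1}$, apply Lemma~\ref{shear} to it with the index $i$, and call the result $W_i$. There are $\gg\rho^{d+1}$ pairs $(\gamma,h)\in X_{i-1}\times W_i$ with $\gamma h\in X_{i-1}$. Since $|X_{i-1}|=O(\rho^d)$ and $|W_i|\le\rho$, there are $\gg\rho^d$ elements $\gamma$ each of which lies in $\gg\rho$ such pairs. They form $X_i$.

We obtain $\gg\rho^{2d}$ paths $\gamma_d,\dots,\gamma_0$ with $\gamma_i\in X_i$ and $\gamma_i^{-1}\gamma_{i-1}\in W_i$. Their base points $z_d,\dots,z_0$ satisfy $z_{i-1}-z_i=s_iw_i+O(1)$ for some real $s_i$. As the $w_i$ form a basis, $z_d$ and $z_0$ determine every $s_i$, and so every $z_i$, up to $O(1)$. Since $\Gap(P)>0$, only boundedly many paths have the same endpoints.

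Thus $\gg\rho^{2d}$ pairs $(\gamma_d,\gamma_0)\in X^2$ have $\gamma_d^{-1}\gamma_0\in W_d\cdots W_1$. This product set has at most $\rho^d$ elements, and the Cauchy--Schwarz inequality gives the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{piece}]
Tile $\R^d$ by cubes of side $T$, and let $\rho\geq T$. At least $\delta_0\rho^d/2$ points of $P\cap B_\rho$ lie in cubes containing $\gg\delta_0T^d$ points of $P$. A hyperplane contains $O(T^{d-1})$ points of $P$ in one cube. So for a large fixed $T$, each of these points is a vertex of a nondegenerate simplex with vertices in $P$ and diameter at most $T\sqrt d$.

The edges of such simplices have finitely many directions. The oriented edge directions determine a nondegenerate simplex, with ordered vertices, up to $\mathcal H$. So the simplices fall into finitely many $\mathcal H$-orbits, independently of $\rho$. Their edge lengths lie between $\Gap(P)$ and $T\sqrt d$. Hence, for a fixed $\tau$ and for one of finitely many bases, there is a $\rho$-admissible set $X$ with $|X|\gg\rho^d$.

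Embed $\R^d$ linearly in the field $\mathbb F$ of real rational functions in one variable. This embeds $\mathcal H$ in the affine group of $\mathbb F$. Let $m_0$ be the largest number of elements of $X$ with the same $t$. Any other line in $\mathbb F^2$ has the form $x=tu+v$. If it contains two elements of $X$, then $u,v\in\R^d$. The base points on it are then collinear in $\R^d$, so there are $O(\rho)$ of them. Lemma~\ref{energy} and Theorem~\ref{affine} give
$$\rho^{3d}\ll m_0^{1/2}\rho^{5d/2}+(m_0+\rho)\rho^{2d}.$$
Since $d\ge2$, we get $m_0\gg\rho^d$.

Let $X'\subset X$ consist of $m_0$ elements with the same $t$. It is again $\rho$-admissible, so $\mathcal E(X')\gg\rho^{3d}$ by Lemma~\ref{energy}. But $\mathcal E(X')$ is the additive energy of the set of base points of $X'$. Theorem~\ref{additive}(1) now provides $Y$.
\end{proof}

\subsection{Step two: $P-P$ is a Meyer set.}
The set $Y$ may miss most of $P\cap B_\rho$. We use Lemma~\ref{M} to show that every point of $P\cap B_\rho$ has neighbors from $Y$ after applying $a_Rk$, for a definite proportion of the rotations $k$.

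\begin{lemma}\label{doubling}
There are $T\in\N$ and $C$ such that, for large $j$, the set $A_j=P\cap B_{2TR_j}$ satisfies $|A_j-A_j|\le C|A_j|$.
\end{lemma}
\begin{proof}
Let $T\in\N$, let $j$ be large in terms of $T$, and write $R=R_j$. By \eqref{density}, Lemma~\ref{piece} with $\rho=2TR$ gives a set $Y\subset A_j$. For $x\in A_j$ and $k\in K$, put
$$N_x(k)=|\{y\in Y:a_Rk(y-x)\in4T\cC\}|,\qquad M_k=M(a_RkP).$$
By \eqref{cone},
$$\int_KN_x(k)\,dk\ge p_R(|Y|-1)\ge c_1T^d,$$
where $c_1>0$ does not depend on $T$, $j$ or $x$.

Note that $4T\cC\subset B_{6T}$. There is $C_1=C_1(d)$ such that $B_{6T}$ is covered by at most $C_1T^d$ unit balls, and its intersection with the union of any line and any slab of width $2$ is covered by at most $C_1T^{d-1}$ unit balls. By Lemma~\ref{M} we can fix $\lambda,T\in\N$ with
$$C_1\E[M\mathbf 1_{M>\lambda}]<c_1/3,\qquad C_1\E M<c_1T/3.$$
By the choice \eqref{family}, the corresponding averages of $M_k$ over $K$ satisfy the same inequalities for large $j$. Let
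$$K_x=\{k:M_k\le\lambda\ \text{ and }\ N_x(k)>C_1T^{d-1}M_k\}.$$
Since $N_x(k)\le C_1T^dM_k$, the complement of $K_x$ contributes at most $\frac23c_1T^d$ to $\int_K N_x$. Therefore $K_x$ has measure at least $c_2=c_1/(3C_1\lambda)$.

Let $k\in K_x$. Take any $y$ counted by $N_x(k)$. By the choice of $C_1$, there is another such point $y'$ for which $x,y,y'$ are not collinear and $|(a_Rk(y'-y))_1|\ge1$. Then $u=y'-y$ belongs to
$$Z_k=\{u\in Y-Y:|u|\ge R,\ |a_Rku|\le12T\}.$$
If $u\in Z_k$, then $|(ku)'|\le12TR^{-d/(d-1)}|u|$. For a given $u$, this holds on a set of $k$ of measure $O(R^{-d})$. As $|Y-Y|=O(R^d)$, the integrals $\int_K|Z_k|\,dk$ are bounded in $j$. So are the integrals $\int_KL_{6T}(a_RkP)\,dk$, by \eqref{family}. Hence there is $\lambda'$, independent of $j$, such that
$$K'=\{k:|Z_k|\le\lambda'\ \text{ and }\ L_{6T}(a_RkP)\le\lambda'\}$$
has measure at least $1-c_2/2$.

The vector $y-x$ is determined by $u$ and the two distinct lines $\R(y-x)$ and $\R(y'-x)$. So for each $k\in K'$ there is a set $F_k$ of at most $\lambda'^3$ vectors, independent of $x$, such that
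$$k\in K_x\quad\Longrightarrow\quad x\in Y-F_k.$$

Let $F\subset A_j$ be a maximal set in which no two distinct elements differ by an element of $Y-Y$. A translate of $Y$ contains at most one point of $F$. So each $k\in K'$ lies in $K_x$ for at most $\lambda'^3$ points $x\in F$. Integrating over $K'$ gives $|F|\le2\lambda'^3/c_2$. By maximality, $A_j\subset F+Y-Y$. Theorem~\ref{additive}(2) now gives
$$|A_j-A_j|\le|F|^2\,|2Y-2Y|\le|F|^2c_0^{-4}|A_j|.\qedhere$$
\end{proof}

\begin{lemma}\label{isMeyer}
$P-P$ is a Meyer set.
\end{lemma}
\begin{proof}
Let $S\subset4P-4P$ be a finite set of diameter less than $\Gap(P)$. For large $j$ we have $S\subset4A_j-4A_j$. By Lemma~\ref{doubling} and Theorem~\ref{additive}(2),
$$|S|\,|A_j|=|S+A_j|\le|5A_j-4A_j|\le C^9|A_j|.$$
So $|S|\le C^9$. Hence $0$ is isolated in $4P-4P$, that is, $2P-2P$ is uniformly discrete.

Suppose that $z_1,\dots,z_n\in\R^d$ satisfy $z_i-z_l\notin P-P+B_1$ for $i\ne l$. For large $j$, the union of the sets $A_j+z_i$ is a $\min(1,\Gap(P))$-separated subset of $B_{4TR_j}$ with $n|A_j|$ points. By \eqref{density}, $n$ is bounded. For a maximal such family, the sets $z_i+P-P+B_1$ cover $\R^d$. So $P-P$ is relatively dense.
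\end{proof}

\subsection{Step three: an invariant lattice.}
It remains to choose a cut-and-project scheme equivariantly. Let $\Gamma$ be the group generated by $P$. For $x_0\in P$, the Meyer set $x_0+P-P$ contains $P$ and generates $\Gamma$. By Theorem~\ref{Meyer}, $\Gamma$ is a lattice in the finite dimensional space $U=\Gamma\otimes_\Z\R$, and there is a linear map $\iota:\R^d\to U$ such that the homomorphism
$$\Gamma\to U,\qquad u\mapsto u^*=u\otimes1-\iota(u),$$
is bounded on $P$.

A linear map which is bounded on the relatively dense set $P-P$ is zero. Hence $\iota$ is unique. For the same reason $p\circ\iota=\mathrm{id}$, where $p:U\to\R^d$ is the natural map. Thus $U=\iota(\R^d)\oplus\ker p$, and
$$\cL=\{(u,u^*):u\in\Gamma\}$$
is a lattice in $\R^d\times\ker p$.

The set $P^*=\{u^*:u\in P\}$ is bounded and spans $\ker p$. Among the ellipsoids centered at $0$ which contain it, there is a unique one of least volume. Take this ellipsoid as the unit ball of $\ker p$, and identify $\ker p$ with $\R^m$ by a uniformly random orthonormal basis. Then $\cL$ is a random lattice in $\R^d\times\R^m$, and $P\subset\Lambda(\cL)$.

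Now let $P$ vary. After enumerating the points of $P$ by Borel maps, all these data are Borel functions of $P$. An element $g\in G$ induces an isomorphism $U(P)\to U(gP)$. By the uniqueness of $\iota$, it respects the two decompositions, acts as $g$ on the summand $\R^d$, and carries $P^*$ onto $(gP)^*$. So it is an isometry on the second summand. Therefore the joint law of $(P,\cL)$ is $G$-invariant.

Since $P$ is ergodic, almost every ergodic component of this joint law has the law of $P$ as its first marginal, and satisfies $P\subset\Lambda(\cL)$. Take such a component. On it, $m$ and the covolume of $\cL$ are constant. Ratner's theorem \cite{Ratner} states that a probability measure on the space of lattices of a fixed covolume, invariant and ergodic under a connected group generated by unipotent one-parameter subgroups, is homogeneous. Hence $\cL$ is homogeneous and $P$ is arithmetic.

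\subsection{Proof of Theorem~\ref{main}}
\begin{proof}
We have shown that (2) implies (1).

Assume (1). Then $P-P$ lies in the projection of $\cL\cap\{|x^*|\le2\}$. So it is locally finite, and
$$C(P)=\sup_{R\ge1}\ p_R\,|(P-P)\cap B_{2R}|$$
is almost surely finite. Apply Lemma~\ref{mean} to $f=\min(|(P-P)\cap\cC|,\lambda)$. By \eqref{cone}, almost surely $\E f\le C(P)$ for every $\lambda\in\N$. Hence $(P-P)\setminus\{0\}$ has finite intensity, and
$$\Prob(\Gap(P)<\varepsilon)\le\E\,|((P-P)\setminus\{0\})\cap B_\varepsilon|=O(\varepsilon^d).$$
This is (2).

Clearly (2) implies (3), and (3) implies (4). If $d\ge3$ and (4) holds, then Theorem~\ref{closed} applies to $D=\overline{P-P}$ and gives (2).
\end{proof}

\section{A corollary}
The following dichotomy needs no ergodicity. In particular, it applies to every $\ASL(d,\R)$-invariant point process with $d\geq3$.

\begin{corollary}
Let $d\ge3$ and let $P\subset\R^d$ be an invariant random set. Almost surely, either $P-P$ is dense in $\R^d$, or $P$ generates a finitely generated group and all the sumsets $iP-jP$ are uniformly discrete.
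\end{corollary}
\begin{proof}
By ergodic decomposition, assume that $P$ is ergodic. If $P-P$ is not almost surely dense, then $P\subset\Lambda(\cL)$ by Theorem~\ref{main}. So $P$ lies in the projection of $\cL$, which is a finitely generated abelian group. The difference set of $iP-jP$ lies in the projection of $\cL\cap\{|x^*|\le2(i+j)\}$, which is locally finite.
\end{proof}

\begin{remark}
The inclusion $P\subset\Lambda(\cL)$ cannot be replaced by an equality, since deleting points independently preserves both invariance and uniform discreteness. Condition (3) cannot be weakened to $M(P)<\infty$. Indeed, if $\cL\subset\R^d$ is a Haar random lattice, then $P=\cL\cup\sqrt2\,\cL$ has $M(P)<\infty$, while $P-P$ is dense by Kronecker's theorem.
\end{remark}

\end{document}
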